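# Excursion operators, quadratic base change and the fundamental lemma of Jacquet and Ye at arbitrary level

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ngô proved, in equal characteristic, that the Jacquet–Ye matching of Kloosterman integrals on $\mathrm{GL}(n)$ is compatible with base change of spherical Hecke algebras. We replace the spherical Hecke algebra by the whole spectral Bernstein centre. The result holds for test functions of any level, for quasi-split groups of every type, and for every separable quadratic extension of a local function field, in every characteristic.

## Introduction

Let $F$ be a local field of characteristic $p>0$ and $\psi$ a non-trivial character of $F$. Let $E/F$ be a separable quadratic extension, with conjugation $x\mapsto\bar x$ and quadratic character $\eta$. Let $G$ be a connected quasi-split reductive group over $F$, with a rational pinning and Borel subgroup $TN$. Write $\chi_i$ for the coordinates of $N$ along the simple roots $\alpha_i$, and put
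$$\chi=\sum_i\chi_i,\qquad \theta=\psi\circ\chi,\qquad \theta'=\psi\circ\mathrm{tr}_{E/F}\circ\chi .$$

The role of transposition is played by the anti-involution $\tau$ of $G$ that fixes $T$ pointwise and exchanges the pinned root subgroups of $\alpha_i$ and $-\alpha_i$. The group $G(E)$ acts on
$$S(F)=\{s\in G(E)\mid \tau(\bar s)=s\}$$
by $s\cdot g=\tau(\bar g)sg$. For $a\in T(F)$, $f\in C_c^\infty(G(F))$ and $\Phi\in C_c^\infty(S(F))$, the Kloosterman integrals are
$$I(a,f)=\int_{N(F)^2}f(\tau(n_1)an_2)\,\theta(n_1n_2)\,dn_1dn_2,\qquad J(a,\Phi)=\int_{N(E)}\Phi(a\cdot n)\,\theta'(n)\,dn .$$

To have a transfer factor, we assume given an $F$-rational character $\delta$ of $T$ with all $\langle\delta,\alpha_i^\vee\rangle$ odd. For $\mathrm{GL}(n)$ one takes $(n-1,\dots,1,0)$, and for a simply connected group the half-sum $\rho$ of the positive roots. Any $G$ acquires such a character after a central extension by $\mathbb G_m$ [BG, §5.3]. We say that $f$ and $\Phi$ *match* if
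$$I(a,f)=\eta(\delta(a))\,J(a,\Phi)\qquad\text{for all }a\in T(F).$$

For $G=\mathrm{GL}(n)$ and $E/F$ unramified, Theorem 4 of Ngô [N2] says the following. The unit functions match, and they still match when a spherical Hecke operator of $G(E)$ is applied on one side and its base change on the other.

Base change makes sense beyond the spherical algebra. Genestier and Lafforgue [GL] attach to each irreducible smooth representation $\pi$ a semisimple parameter $\varphi_\pi$, which is also that of Fargues and Scholze [FS], [LH]. Let $\zeta$ be a function on the conjugacy classes of semisimple parameters $W_E\to{}^LG$. Call $\zeta$ *admissible* if
$$\Pi\mapsto\zeta(\varphi_\Pi)\qquad\text{and}\qquad\pi\mapsto\zeta(\varphi_\pi|_{W_E})$$
are given by elements of the Bernstein centres of $G(E)$ and $G(F)$. We denote these elements by $\zeta$ and $b(\zeta)$. They act on $C_c^\infty(S(F))$ and $C_c^\infty(G(F))$ through right translation. Every element of the spectral Bernstein centre of $G_E$ is admissible. In particular, so is every excursion function $\varphi\mapsto u(\varphi(\gamma_1),\dots,\varphi(\gamma_r))$, where $\gamma_i\in W_E$ and $u$ is a regular function invariant under simultaneous conjugation by $\hat G$.

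**Theorem 1.** *Let $f\in C_c^\infty(G(F))$ and $\Phi\in C_c^\infty(S(F))$ match. For every admissible $\zeta$ and every $a\in T(F)$,*
$$I(a,b(\zeta)f)=\eta(\delta(a))\,J(a,\zeta\Phi).$$

There is no condition on $p$, on the level of $f$ and $\Phi$, or on the ramification of $G$ and $E/F$. Matching pairs are plentiful, since every function in $C_c^\infty(T(F))$ is a Kloosterman integral on both sides. Ngô's theorem is the case where $G=\mathrm{GL}(n)$, $E/F$ is unramified, $f$ and $\Phi$ are the unit functions, and $\zeta$ is a function of the image of Frobenius.

The spherical identity was conjectured by Jacquet and Ye [JY], and a version for unitary groups by Flicker [Fl]. For $\mathrm{GL}(n)$ over $p$-adic fields, Jacquet proved smooth transfer [J1] and, for odd $p$, the fundamental lemma [J2], [J3]. Offen extended it to all spherical functions on $S(F)$ [Of], and Mao and Wan gave a local proof of that extension [MaW]. The Bessel identities of Feigon, Lapid and Offen [FLO] essentially contain the $p$-adic analogue of Theorem 1 for $\mathrm{GL}(n)$. I know of no earlier result at arbitrary level for general groups. The statement is modelled on conjectures of Haines [Hai] and Scholze–Shin [SS] for twisted endoscopic transfer; see [Li] for principal series blocks in that setting.

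The paper has two parts.

Part I treats the unit functions, which we need at almost all places of a global field. As in [N1], the point is to compute the action of an involution on the cohomology of a Kloosterman sum (Theorem 2). We deform the sum over the zastava space of [FM], [BFGM], whose involution appears in [BDF]. This reduces the problem to the two top cohomological degrees, as in Gaitsgory's work on twisted Whittaker sheaves [Ga].

Part II proves Theorem 1 by comparing two simple trace formulas, in the tradition of Clozel [Cl] and Hales [Hal], and using V. Lafforgue's global parameters. Hecke eigenvalues determine such a parameter only element by element, and this is weaker than determining its conjugacy class [Lar]. Section 3 gives local conditions under which the two notions agree (Theorem 3). For Zariski dense image this agreement is shown in [BHKT], and controlling the image by an auxiliary place is an idea used in [GHS]. Section 4 imposes our conditions by test functions with non-zero Kloosterman integrals. Section 5 makes the comparison, and Section 6 records a consequence and the limits of the method.

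Throughout, we fix $\ell\ne p$ and identify $\bar{\mathbb Q}_\ell$ with $\mathbb C$.

# Part I. The unit element

## 1. The geometric situation

### 1.1. Changing the additive character

For $c\in F^\times$ put $\iota_c(g)=\mathrm{Ad}(\rho^\vee(c))(g)\,(2\rho^\vee)(c)$. This automorphism of the variety $G$ commutes with $\tau$, so it also acts on $S$. It sends $\tau(n_1)an_2$ to $\tau(n_1')\,a\,(2\rho^\vee)(c)\,n_2'$, where $n\mapsto n'$ is an automorphism of $N$ with $\chi(n)=c\chi(n')$. That automorphism has the same modulus on $N(E)$ as on $N(F)^2$. A change of variables gives the following.

**Lemma 1.1.1.** *Suppose that $\eta(c)=1$ and that $\iota_c$ fixes $f$ and $\Phi$. Then $f$ and $\Phi$ match for $\psi$ if and only if they match for $x\mapsto\psi(cx)$.*

For a given pair, the hypothesis holds for all $c$ close to $1$.

### 1.2. Local sums

Until the end of 2.2, $G$ is a pinned reductive group over $\kappa=\bar{\mathbb F}_q$. We put $\mathcal O=\kappa[[\varpi]]$ and $L=\kappa((\varpi))$, and $\mathcal L$ is an Artin–Schreier sheaf on $\mathbb G_a$. For $a\in T(L)$, set
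$$X(a)=\{(n_1,n_2)\in (N(L)/N(\mathcal O))^2\mid \tau(n_1)an_2\in G(\mathcal O)\}.$$
Put $x_i=\chi_i(n_1)$ and $y_i=\chi_i(n_2)$, which lie in $L/\mathcal O$, and
$$h=\sum_i\mathrm{res}\,(x_i+y_i)\,d\varpi .$$
The exchange of $n_1$ and $n_2$ is an involution of $X(a)$ preserving $h$. We denote it again by $\tau$.

In the affine Grassmannian, let $Y_+^\mu$ and $Y_-^\mu$ be the orbits of $\varpi^\mu$ under $N(L)$ and $\tau(N)(L)$. Write $a=\varpi^\nu a_0$ with $a_0\in T(\mathcal O)$. The map
$$(n_1,n_2)\mapsto an_2G(\mathcal O)=\tau(n_1)^{-1}G(\mathcal O)$$
identifies $X(a)$ with $Y_+^\nu\cap Y_-^0$. We use the following standard facts [MV, §3], [BFGM], [HR, §3].

- The intersection $Y_+^\nu\cap Y_-^\mu$ is empty unless $\nu-\mu$ is a sum of simple coroots. It is then of finite type, of dimension at most the number $|\nu-\mu|$ of terms in that sum.
- The closure of $Y_-^0$ is $\bigcup_{\mu\ge0}Y_-^\mu$, and $Y_-^0$ is open in it.
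- Let $M_j$ be the Levi subgroup with roots $\pm\alpha_j$. The union $\bigcup_{m\in\mathbb Z}Y_-^{m\alpha_j^\vee}$ is locally closed. Projection from the opposite parabolic to $M_j$ defines a morphism $r_j$ from this union to the affine Grassmannian of $M_j$.

**Theorem 2.** *Suppose that $\nu$ is a sum of $d$ simple coroots. Then $\tau$ acts on $H_c^*(X(a),h^*\mathcal L)$ by $(-1)^d$.*

We shall need the case $\nu=d\alpha_i^\vee$ explicitly. The principal minors of index $j\ne i$ are then units. So $\tau(n_1)an_2$ is an $\mathcal O$-point of the open cell attached to $M_i$, and $n_1,n_2$ can be taken in the root subgroup of $\alpha_i$. A computation in $\mathrm{SL}(2)$ shows that $X(a)$ is given by
$$\varpi^dx_i\in\mathcal O,\qquad\varpi^dy_i\in\mathcal O,\qquad\alpha_i(a_0)\varpi^dx_iy_i+\varpi^{-d}\in\mathcal O.\tag{1}$$

### 1.3. Global sums

Let $\nu=\sum d_i\alpha_i^\vee$ and $d=\sum d_i$. Let $Q_\nu$ be the affine space of families $P=(P_i)$ of monic polynomials in $t$ of degrees $d_i$, and put $a_P=\prod\alpha_i^\vee(P_i)$. For a $\kappa$-algebra $R$, let $\mathcal X_\nu(R)$ be the set of triples $(P,n_1,n_2)$ with
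$$P\in Q_\nu(R),\qquad n_1,n_2\in N\big(R[t,1/\textstyle\prod P_i]\big)/N(R[t]),\qquad\tau(n_1)a_Pn_2\in G_{sc}(R[t]).$$
This is the open zastava space. We recall a proof of the properties we need, valid in any characteristic. The lifting argument is of the kind used in [MuW].

**Proposition 1.3.1.** *The scheme $\mathcal X_\nu$ is affine and smooth, and all its components have dimension at least $2d$.*

*Proof.* Assume $G=G_{sc}$ and let $\Delta_i$ be the principal minors. Each $n_j$ has a unique representative equal to $1$ at $t=\infty$. So $\mathcal X_\nu(R)$ is the set of $g\in G(R[t])$ such that each $\Delta_i(g)$ is monic of degree $d_i$ and the unipotent factors in the Gauss decomposition of $g$ equal $1$ at infinity. These conditions are closed, and they bound the degree of $g$ in a faithful representation. Hence $\mathcal X_\nu$ is affine of finite type.

Let $R=\tilde R/\mathfrak i$ with $\mathfrak i^2=0$, and lift $g$ to $\tilde g\in G(\tilde R[t])$. Euclidean division gives $\Delta_i(\tilde g)=\tilde P_i(1+e_i)$ with $\tilde P_i$ monic and $e_i\in\mathfrak i[t]$. The Gauss decomposition of $\tilde g\prod\alpha_i^\vee(1+e_i)^{-1}$ is a point of $\mathcal X_\nu(\tilde R)$ lifting $g$. This proves smoothness.

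The tangent space at $g$ is $\mathfrak g[t]\cap\Lambda$, where
$$\Lambda=\mathrm{Ad}(n_2)^{-1}\Big(\mathrm{Ad}(a_P)^{-1}\,t^{-1}\mathfrak b^-[[t^{-1}]]\ \oplus\ t^{-1}\mathfrak n[[t^{-1}]]\Big).$$
This lattice has index $\langle2\rho,\nu\rangle=2d$ relative to $t^{-1}\mathfrak g[[t^{-1}]]$, which is a complement of $\mathfrak g[t]$. So the intersection has dimension at least $2d$. $\square$

Let $U\subset\mathbb A^1$ be open and let $u:U\to T$ be a morphism. Let $Q_{\nu,U}\subset Q_\nu$ be the open set of families whose zeros lie in $U$. Over this set, replace $n_2$ by $u^{-1}n_2u$. Then $\mathcal X_\nu$ becomes the space of triples for which $\tau(n_1)a_Pu\,n_2$ is regular on $U$.

In this form it carries the involution $\tau$ exchanging $n_1$ and $n_2$. It also carries a $\tau$-invariant function $h$, the sum of the residues of $(\chi(n_1)+\chi(n_2))dt$ at the points of $U$. Its fibre over $P$ is the product, over the zeros $x$ of $\prod P_i$, of the varieties $X(a_Pu)$ formed with the uniformizer $t-x$. This decomposition respects $\tau$, and $h$ is the sum of the local functions.

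## 2. Proof of Theorem 2

### 2.1. The two top degrees

**Proposition 2.1.1.** *If $d\ge2$, then $H_c^j(X(a),h^*\mathcal L)=0$ for $j\ge2d-1$.*

*Proof.* The group $T_{ad}(\mathcal O)=\prod_i\mathcal O^\times$ acts on $X(a)$ by $(n_1,n_2)\mapsto(u^{-1}n_1u,\,un_2u^{-1})$. This sends $(x_i,y_i)$ to $(u_i^{-1}x_i,u_iy_i)$. For large $m$ the action factors through the connected group $A=\prod_i(\mathcal O/\varpi^m)^\times$.

A closed subset of dimension less than $d$ has no cohomology in degrees $\ge2d-1$. It is therefore enough to prove the vanishing on $C^\circ$, for each component $C$ of dimension $d$. Here $C^\circ\subset C$ is a dense $A$-stable open set that meets no other component and on which the pole orders of all $x_i,y_i$ are constant. Let $e_i$ be the larger of the pole orders of $x_i$ and $y_i$ on $C^\circ$.

Suppose first that $\sum e_i\ge2$. Pull back $h^*\mathcal L$ by the action map $A\times C^\circ\to C^\circ$. The cohomology of the pullback is $H_c^*(A)\otimes H_c^*(C^\circ,h^*\mathcal L)$. On a fibre of the second projection, the cohomology is a tensor product over $i$. The $i$-th factor is the cohomology of $(\mathcal O/\varpi^m)^\times$ for the function $\mathrm{res}(u^{-1}x_i+uy_i)d\varpi$.

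- If $e_i=1$, the local system is non-trivial, so this factor vanishes in its top degree.
- If $e=e_i\ge2$, let $x,y$ be the coefficients of $\varpi^{-e}$ in $x_i,y_i$, and let $u_0$ be the constant term of $u$. Multiplying $u$ by $1+s\varpi^{e-1}$ adds $s(u_0y-u_0^{-1}x)$ to the function. So only the proper closed subset $u_0^2y=x$ contributes, and the factor vanishes in its two top degrees.

The fibre cohomology thus lies in degrees $\le2\dim A-2$. The total cohomology lies in degrees $\le2\dim A+2d-2$, which gives the claim.

In the remaining case there is an $i$ such that, on $C$, we have $x_j=y_j=0$ for $j\ne i$, while $x_i=x/\varpi$ and $y_i=y/\varpi$ for regular functions $x,y$.

**Lemma 2.1.2.** *The function $xy$ is not constant on $C$.*

*Proof of the lemma.* Let $\bar C$ be the closure of $C$ in $Y_+^\nu$. The function $y$ extends to $\bar C$. The subset $C=\bar C\cap Y_-^0$ is open and affine. Its complement contains $\varpi^\nu$, the limit of every point under $\rho^\vee$, so it is non-empty and of pure dimension $d-1$. By the dimension bound in 1.2, each generic point $\xi$ of this complement lies in some $Y_-^{\alpha_j^\vee}$.

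Let $V\subset\kappa(C)$ be a discrete valuation ring dominating the local ring at $\xi$. Suppose that all coefficients of $x_j$ lie in $V$. Since the Grassmannian of $M_j$ is separated, $r_j(\xi)$ then lies in the orbit of $1$ under the loop group of the negative root subgroup. But it lies in the orbit of $\varpi^{\alpha_j^\vee}$. This contradiction shows that $j=i$ and $x\notin V$. In particular $x\ne0$. Applying this to $\tau(C)$ gives $y\neq0$.

Now suppose that $xy$ is constant. The constant is non-zero, so $y$ vanishes at every $\xi$, hence on $\bar C\setminus C$. The non-empty closed subset $\{y=1\}$ of $\bar C$ is therefore contained in $C$. It is stable under the sum of the fundamental coweights of index $j\ne i$, and every point of $Y_+^\nu$ has a limit in $Y_+^\nu$ under this cocharacter. So $C$ contains a fixed point of it. At that point $n_1$ and $n_2$ lie in the root subgroup of $\alpha_i$, which forces $\nu=d\alpha_i^\vee$. By (1), $x_i$ and $y_i$ then have poles of order $d\ge2$, a contradiction. $\square$

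*End of the proof.* Using the $i$-th fundamental coweight, write $C^\circ=\mathbb G_m\times C_1$ with $C_1=\{x=1\}$. The variety $C_1$ is irreducible of dimension $d-1$, and $y:C_1\to\mathbb G_m$ is dominant by the lemma. Integration over $\mathbb G_m$ gives
$$H_c^j(C^\circ,h^*\mathcal L)=H_c^{j-1}(C_1,y^*\mathrm{Kl}_2),$$
where $\mathrm{Kl}_2$ is the Kloosterman sheaf of rank two. Its geometric monodromy group is $\mathrm{SL}(2)$ [Ka, Theorem 11.1]. This group is connected, so it is also the monodromy group of $y^*\mathrm{Kl}_2$ on the smooth locus of $C_1$. Hence $H_c^{2d-2}(C_1,y^*\mathrm{Kl}_2)=0$. $\square$

### 2.2. Induction on $d$

For $d=0$, $X(a)$ is a point. For $d=1$, (1) shows that $X(a)$ is a hyperbola $xy=c$ with $h=x+y$. The map $h$ is the quotient by $\tau$. The $\tau$-invariant part of the cohomology is thus $H_c^*(\mathbb A^1,\mathcal L)=0$.

Let $d\ge2$. Since $X(a)$ is of finite type, it does not change when $a_0$ is multiplied by an element close to $1$. We may therefore assume that $a_0$ is the expansion at $0$ of a morphism $u:U\to T$, with $0\in U$.

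Let $\mathcal K$ be the direct image with compact supports of $h^*\mathcal L$ on $Q_{\nu,U}$, for the family of 1.3. Let $\mathcal K^-$ be the direct summand on which $\tau$ acts by $-(-1)^d$. By induction and the Künneth formula, $\mathcal K^-$ is supported on the curve where all the zeros coincide.

By Proposition 1.3.1 and Artin's theorem [BBD, 4.1.2], $\mathcal K^-[2d]$ lies in perverse degrees $\ge0$. As it is supported on a curve, the stalks of $\mathcal K^-$ lie in degrees $\ge2d-1$. They vanish by Proposition 2.1.1. This proves Theorem 2. $\square$

### 2.3. The unit functions

We return to the notation of the introduction.

**Corollary 2.3.1.** *Suppose that $G$ and $E/F$ are unramified and that $\psi$ has conductor $\mathcal O_F$. Use the integral model given by the pinning, and give the integral points of $N$ volume $1$. Then the characteristic functions of $G(\mathcal O_F)$ and $S(\mathcal O_F)$ match.*

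*Proof.* The pinned group $G$ comes from the residue field $\mathbb F_q$. By Lemma 1.1.1 we may assume that $\psi(x)=\psi_0(\mathrm{res}\,x\,d\varpi)$. By Grothendieck's trace formula, $I(a)$ is the trace of $\mathrm{Fr}$ on $H_c^*(X(a),h^*\mathcal L)$. The fixed points of $\mathrm{Fr}\circ\tau$ are the points of $X(a)$ of the form $(\bar n,n)$ with $n\in N(E)/N(\mathcal O_E)$. So $J(a)$ is the trace of $\mathrm{Fr}\circ\tau$. If $X(a)$ is not empty, then $\eta(\delta(a))=(-1)^{\langle\delta,\nu\rangle}=(-1)^d$, and Theorem 2 applies. $\square$

# Part II. The Bernstein centre

## 3. Rigidity of parameters

### 3.1. Recollections

Let $W$ be the Weyl group of $(\hat G,\hat T)$. A semisimple element of $\hat G$ is *strongly regular* if its centralizer is a maximal torus. We use three known properties of $\pi\mapsto\varphi_\pi$.

**(P1)** It is compatible with normalized parabolic induction and with twisting by characters. For tori it is given by class field theory [FS, Theorem IX.0.5].

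**(P2)** Let $\pi$ be a cuspidal automorphic representation of a connected reductive group over a global function field, with central character of finite order. Then there is a continuous, almost everywhere unramified Galois parameter $\sigma$, whose image has reductive Zariski closure, such that $(\sigma|_{W_v})^{ss}=\varphi_{\pi_v}$ at every place $v$ [La, Theorem 12.3], [GL], [LH, Theorem A].

**(P3)** Let $G$ be split over a local function field $K$ with residue field $\mathbb F_Q$. For $w\in W$, the characters of the finite torus of type $w$ correspond to the $s\in\hat T$ with $s^Q=w(s)$. If $s$ is strongly regular, let $R_s$ be the associated irreducible Deligne–Lusztig representation of $G(\mathbb F_Q)$. If $\pi|_{G(\mathcal O_K)}$ contains $R_s$, then $\varphi_\pi$ is tame, and the image of inertia is conjugate to the group generated by $s$.

Property (P3) is due to Eteve [Et, Theorem 2.3.9]; see also [CF]. The non-cuspidal case follows from the cuspidal case by (P1) and [MP, §6].

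**Lemma 3.1.1.** *Let $\sigma$ be an $\ell$-adic parameter of a local Weil group $W_K$, with semisimplification $\varphi$. Let $I'$ be a normal subgroup of $W_K$ contained in inertia. If $\varphi(I')$ lies in $\hat T$ and contains a strongly regular element, then $\sigma$ is conjugate to $\varphi$.*

*Proof.* In the Weil–Deligne parameter of $\sigma$, inertia has finite image, so the restriction to inertia is conjugate to that of $\varphi$. The monodromy operator commutes with this image, hence is zero. The image of $\sigma$ normalizes the centralizer of $\sigma(I')$, which is a maximal torus. So its Zariski closure is reductive, and $\sigma$ is semisimple. $\square$

### 3.2. Large subgroups

In 3.2 and 3.3, $\alpha$ denotes a root of $\hat G$, with root subgroup $U_\alpha$ and reflection $r_\alpha$. Fix a $W$-invariant Euclidean norm on $X^*(\hat T)$.

Call $s\in\hat T$ *$m$-generic* if $\lambda(s)\ne1$ for all non-zero $\lambda$ of norm at most $m$. Given finitely many non-trivial homomorphisms from $\hat T$ to tori, none of them kills an $m$-generic element once $m$ is large. Below, $m$ is fixed and large in this sense; it depends only on $\hat G$.

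A closed reductive subgroup $H\subset\hat G$, possibly disconnected, is *large* if for each $w\in W$ some conjugate of $H$ contains both an $m$-generic element of $\hat T$ and a lift of $w$.

**Lemma 3.2.1.** *There is an integer $m_0$, depending only on $\hat G$, such that every large $H$ has the following properties after conjugation.*

1. *A semisimple $x\in H$ with $x^{m_0}$ strongly regular is $H$-conjugate into $\hat T$.*
2. *$H\cap\hat T$ contains an $m$-generic element, and $N_H(\hat T)$ maps onto $W$.*
3. *$H$ is generated by $N_H(\hat T)$ and the $U_\alpha$ for $\alpha\in\Psi$, where $\Psi=\{\alpha\mid U_\alpha\subset H\}$ is $W$-stable.*

*Proof.* Let $N_0$ be the normalizer in $H$ of a maximal torus of $H^\circ$. Then $H=H^\circ N_0$, and every semisimple element of $H$ is $H$-conjugate into $N_0$. The group $N_0$ is an extension of a finite group by a torus, so it has a Zariski dense increasing union of finite subgroups. By Jordan's theorem on finite linear groups, there is an $m_0$ depending only on $\hat G$ such that all $m_0$-th powers in $N_0$ commute.

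Consider the $x\in N_0$ with $x^{m_0}$ strongly regular. Such elements exist because $H$ is large. Their $m_0$-th powers commute, so they all lie in a single maximal torus of $\hat G$, and $N_0$ normalizes this torus. Conjugate $H$ so that it is $\hat T$. This gives (1).

For $w\in W$, take in $H$ a conjugate $(s',n')$ of a pair consisting of an $m$-generic element and a lift of $w$. By (1) we may assume $s'\in\hat T$. The conjugating element then normalizes $\hat T$. So $s'$ is $m$-generic and $n'$ lifts a conjugate of $w$. A subgroup of $W$ meeting every conjugacy class is $W$, which gives (2).

The numbers $\alpha(s')$ are distinct and different from $1$. So $\mathrm{Lie}\,H$ is the sum of a subspace of $\mathrm{Lie}\,\hat T$ and of root spaces. With (2) and $H=H^\circ N_0$, this gives (3). $\square$

**Proposition 3.2.2.** *Let $H$ be large, and let $j:H\to\hat G$ be an algebraic homomorphism such that $j(x)$ is conjugate to $x$ for all semisimple $x$. Then $j$ is conjugation by an element of $\hat G$.*

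*Proof.* Place $H$ as in the lemma and let $s\in H\cap\hat T$ be $m$-generic. After conjugating $j$ we have $j(s)=s$, hence $j(H\cap\hat T)\subset\hat T$.

Let $x\in H\cap\hat T$. For $0\le i\le|W|$ there is $w_i\in W$ with $j(x)s^i=w_i(xs^i)$. Two of the $w_i$ are equal. Their common value fixes a power of $s$ with exponent between $1$ and $|W|$, so it is $1$. Thus $j$ is the identity on $H\cap\hat T$. Applying $j$ to $nsn^{-1}$ shows that $j(n)\in\hat Tn$ for $n\in N_H(\hat T)$.

Let $\alpha$ be simple, let $n_\alpha\in H$ lift $r_\alpha$, and write $j(n_\alpha)=c_\alpha n_\alpha$. We claim that $c_\alpha\in\alpha^\vee(\mathbb C^\times)$. Choose $s_1,c_1\in\ker\alpha$ congruent to $s,c_\alpha$ modulo $\alpha^\vee(\mathbb C^\times)$. Let $t_0\in\hat T$ be conjugate to $n_\alpha$ in the Levi subgroup of $\alpha$. We have
$$tn_\alpha t^{-1}=\alpha^\vee(\alpha(t))\,n_\alpha\qquad(t\in\hat T).\tag{2}$$
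Hence $s^in_\alpha$ is conjugate to $s_1^it_0$, and $j(s^in_\alpha)$ is conjugate to $s_1^ic_1t_0$. As before, a single $w$ satisfies $s_1^ic_1t_0=w(s_1^it_0)$ for two indices $0\le i<i'\le|W|$. This $w$ fixes
$$s_1^{2(i'-i)}=(s\,r_\alpha(s))^{i'-i}.$$
Only $1$ and $r_\alpha$ fix the wall of $\alpha$ pointwise, so genericity gives $w\in\{1,r_\alpha\}$. Then $c_1=w(t_0)t_0^{-1}$ lies in $\alpha^\vee(\mathbb C^\times)$, as claimed.

If $\alpha\in\Psi$, then $j$ multiplies the root spaces of $\pm\alpha$ by scalars, since it commutes with $\mathrm{Ad}(s)$. These scalars have the form $e_\alpha^{\pm1}$, since $j$ fixes $\alpha^\vee$.

Choose $t\in\hat T$ with $\alpha(t)=e_\alpha$ for the simple roots in $\Psi$, and $\alpha^\vee(\alpha(t))=c_\alpha$ for the other simple roots. Then $j$ and $\mathrm{Ad}(t)$ agree on $H\cap\hat T$, on $U_{\pm\alpha}$ for simple $\alpha\in\Psi$, and on $n_\alpha$ for simple $\alpha\notin\Psi$. These generate $H$. $\square$

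### 3.3. Global parameters

Let $G$ be quasi-split over a global function field $k'$ and split by a Galois extension $\tilde k/k'$ with group $\Gamma'$. Put ${}^LG=\hat G\rtimes\Gamma'$. Let $v$ be a place with decomposition group $\Gamma'$. Call a parameter $\varphi$ at $v$ *principal* if, after conjugation, it takes values in $\hat T\rtimes\Gamma'$ and $\varphi(\gamma)^{m_0}$ is strongly regular for some $\gamma$ in the inertia group of $\tilde k_v$.

**Theorem 3.** *Let $\sigma,\sigma'$ be continuous, almost everywhere unramified Galois parameters whose images have reductive Zariski closures. Suppose that:*

1. *their Frobenius elements have $\hat G$-conjugate semisimple parts at a set of places of density one;*
2. *the Zariski closure $H$ of $\sigma(\mathrm{Gal}_{\tilde k})$ is large;*
3. *at some place $v$ with decomposition group $\Gamma'$, they have the same semisimplification, and it is principal.*

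*Then $\sigma$ and $\sigma'$ are $\hat G$-conjugate.*

*Proof.* Consider the Zariski closure of the image of $(\sigma,\sigma')$. It is reductive because both of its projections are. By Chebotarev's theorem, every $\hat G$-invariant regular function takes the same value on its two coordinates. The kernel of the first projection is therefore a normal subgroup of unipotent elements, hence trivial. So $\sigma'=j\circ\sigma$ for a homomorphism $j$ defined on the closure $\tilde H$ of the image of $\sigma$. By Proposition 3.2.2 we may assume that $j$ is the identity on $H$ and that $H$ is placed as in Lemma 3.2.1.

Let $\Lambda=\sigma(W_v)$, so that $\tilde H=H\Lambda$. By Lemma 3.1.1, both $\sigma|_{W_v}$ and $\sigma'|_{W_v}$ are conjugate to the given principal parameter. Thus $j=\mathrm{Ad}(g)$ on $\Lambda$ for some $g\in\hat G$. By Lemma 3.2.1(1), after replacing $\Lambda$ by an $H$-conjugate we may assume $\sigma(\gamma)\in\hat T$. Then $\Lambda$ normalizes $\hat T$ and a system of simple roots. Also $g\in\hat T$, because $g$ centralizes $\sigma(\gamma)$.

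Let $C\subset\hat T$ be the centralizer of $H$. For $\lambda\in\Lambda$, the elements $\lambda$ and $j(\lambda)$ induce the same automorphism of $H$. Hence $g\,\lambda(g)^{-1}=j(\lambda)\lambda^{-1}$ lies in $C$, and the image of $g$ in $\hat T/C$ is fixed by $\Lambda$.

By (2) and Lemma 3.2.1, the simple roots give an isomorphism
$$\hat T/C\simeq\prod_\alpha\mathbb C^\times/\varepsilon_\alpha,$$
where $\varepsilon_\alpha=1$ for $\alpha\in\Psi$ and $\varepsilon_\alpha=\ker\alpha^\vee$ otherwise. The group $\Lambda$ permutes the factors, so $(\hat T/C)^\Lambda$ is connected. As $\Lambda$ acts through a finite group, $\hat T^\Lambda$ maps onto $(\hat T/C)^\Lambda$. We may therefore take $g\in C$. Then $j=\mathrm{Ad}(g)$ on $H$ as well as on $\Lambda$. $\square$

## 4. The global situation

### 4.1. Choice of the fields

Let $\tilde F/F$ be a finite Galois extension that contains $E$ and splits $G$. Put $\Gamma=\mathrm{Gal}(\tilde F/F)$ and $\Gamma'=\mathrm{Gal}(\tilde F/E)$.

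**Lemma 4.1.1.** *There are a Galois extension of global function fields $\tilde k/k$ with group $\Gamma$ and distinct places $v_0,v_0',v_*$ of $k$ with the following properties. At $v_0$ and $v_0'$ the completed extension is $\tilde F/F$. At $v_*$ the decomposition group is $\Gamma'$, and the residue field is as large as we wish.*

*Proof.* By Krasner's lemma and passage to a decomposition field, there is a $\Gamma$-extension $\tilde k_1/k_1$ having $\tilde F/F$ as a completion. Let $K/E$ be unramified of large prime degree. By weak approximation for polynomials, there is a separable field extension $k/k_1$ with $k\otimes_{k_1}F=F\times F\times K$. Take $\tilde k=\tilde k_1\otimes_{k_1}k$. $\square$

Let $k'=\tilde k^{\Gamma'}$, with quadratic character $\eta$. The action of $\Gamma$ on the pinned root datum defines $G,T,N,\tau,\chi,\delta$ over $k$, and then $S$ is defined using $k'/k$.

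**Lemma 4.1.2.** *For a finite set $\Sigma$ of places not containing $v_0'$, the group $T(k)$ is dense in $\prod_{v\in\Sigma}T(k_v)$.*

*Proof.* The Tate–Nakayama theorem gives an exact sequence
$$\hat H^0(\Gamma,T(\tilde k))\to\bigoplus_v\hat H^0(\Gamma_v,T(\tilde k_v))\to\hat H^{-2}(\Gamma,X_*(T)),$$
in which the summand at $v_0'$ maps isomorphically onto the last group. So every element of $\prod_{v\in\Sigma}T(k_v)$ is the product of an element of $T(k)$ and a norm from $\prod_{v\in\Sigma}T(\tilde k\otimes k_v)$. Weak approximation for the split torus $T_{\tilde k}$ finishes the proof. $\square$

Suppose that $v$ splits in $k'$ into $v',v''$. The component at $v'$ identifies $S(k_v)$ with $G(k_v)$, and the action becomes $s\mapsto\tau(g_{v''})sg_{v'}$. Under this identification $J=I$, so every function matches itself.

### 4.2. Auxiliary test functions

For a local test function $f$, let $V(f)$ be the representation generated by its right translates.

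**Lemma 4.2.1.** *Let $G$ be split over a local function field $K$ with residue field $\mathbb F_Q$, and let the conductor of $\psi$ be the maximal ideal. Let $w\in W$. If $Q$ is large, there is an $f$ with $I(\cdot,f)\ne0$ and with the following property.*

*If $\pi$ is an irreducible quotient of $V(f)$ and $\sigma$ is a local $\ell$-adic parameter with $\sigma^{ss}=\varphi_\pi$, then a conjugate of the image of $\sigma$ contains an $m$-generic element of $\hat T$ and a lift of $w$.*

*If $w$ is a Coxeter element, $V(f)$ is cuspidal.*

*Proof.* Let $r=\dim T$. The group $\{s\in\hat T\mid s^Q=w(s)\}$ has at least $(Q-1)^r$ elements, and its character group is $X^*(\hat T)/(Q-w)X^*(\hat T)$. Since $\|(Q-w)\mu\|\ge(Q-1)\|\mu\|$, the order of a fixed $\lambda\ne0$ in this quotient tends to infinity with $Q$. So the proportion of $m$-generic $s$ tends to $1$. These give at least $cQ^r$ distinct irreducible representations $R_s$, with $c>0$ independent of $Q$.

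Each $R_s$ contains every non-degenerate character of $N(\mathbb F_Q)$ [DM, Chapter 14]. So it has a non-zero matrix coefficient $f_s$ with
$$f_s(\tau(n_1)gn_2)=\theta(n_1n_2)^{-1}f_s(g).$$
Coefficients of distinct irreducible representations are linearly independent.

Suppose that a function with this equivariance is non-zero at $\dot xt$, where $1\ne x\in W$ and $t\in T(\mathbb F_Q)$. Choose a simple root $\alpha$ of $G$ with $x\alpha<0$. Moving the root subgroup of $\alpha$ across $\dot xt$ shows that $\alpha(t)$ can take at most one value. Hence the equivariant functions that vanish on the open cell form a space of dimension $O(Q^{r-1})$. For large $Q$ there are therefore an $m$-generic $s$ and an $\bar a\in T(\mathbb F_Q)$ with $f_s(\bar a)\ne0$.

Let $f$ be the inflation of $f_s$ to $G(\mathcal O_K)$, extended by zero. For a lift $a$ of $\bar a$, the element $\tau(n_1)an_2$ is integral only if $n_1$ and $n_2$ are. So $I(a,f)\ne0$.

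Every irreducible quotient of $V(f)$ contains $R_s$. By (P3) and Lemma 3.1.1 we may assume that $\sigma$ is tame and maps inertia onto $\langle s\rangle$. A Frobenius element conjugates $s$ to $s^Q=w(s)$, so its image lifts $w$.

Finally, $R_s$ is cuspidal when $w$ is a Coxeter element. By the Iwasawa decomposition, its compact induction then has no non-zero proper Jacquet module, and $V(f)$ is a quotient of that induction. $\square$

**Lemma 4.2.2.** *Let $K=k_{v_*}$, with residue field $\mathbb F_Q$. Suppose that $Q$ is large and that $\psi$ is trivial on a sufficiently large compact subgroup of $K$. Then there is an $f$ with $I(\cdot,f)\ne0$ such that every irreducible quotient of $V(f)$ has a principal parameter.*

*Proof.* Let $\vartheta$ be a tame character of $K^\times$ of order $Q-1$ on the units, and put $\mu=\vartheta\circ2\rho$. Take an Iwahori subgroup
$$\mathcal I=(\mathcal I\cap\tau(N))\,(\mathcal I\cap T)\,(\mathcal I\cap N).$$
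The restriction of $\mu$ to $\mathcal I\cap T$ extends to a character of $\mathcal I$ that is trivial on the outer factors. Let $f$ be this character, extended by zero. Then $I(1,f)\ne0$ as soon as $\theta$ is trivial on $\mathcal I\cap N$ and on $\tau(\mathcal I)\cap N$.

An irreducible quotient $\pi$ of $V(f)$ has an $(\mathcal I,\mu)$-eigenvector. By [MP, §6], it embeds in a principal series induced from a character that agrees with $\mu$ on $\mathcal I\cap T$. By (P1), $\varphi_\pi$ takes values in $\hat T\rtimes\Gamma'$.

Put $\tilde K=\tilde k_{v_*}$. The norm maps $T(\mathcal O_{\tilde K})$ into $\mathcal I\cap T$, and $\mu\circ\mathrm{Nm}=(\vartheta\circ\mathrm{Nm})\circ2\rho$. So the inertia group of $\tilde K$ maps onto the image, under $2\rho:\mathbb C^\times\to\hat T$, of a group of roots of unity of order at least $(Q-1)/|\Gamma'|$. The element $(2\rho)(x)^{m_0}$ is strongly regular for all but finitely many $x$, and the lemma follows. $\square$

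## 5. Proof of Theorem 1

Let $f$ and $\Phi$ match. Suppose that the locally constant function
$$D(a)=I(a,b(\zeta)f)-\eta(\delta(a))J(a,\zeta\Phi)$$
is not identically zero on $T(F)$. We shall derive a contradiction.

### 5.1. The global test functions

Take the fields of 4.1, with $k_{v_0}=F$. Choose distinct places $v_w$, for $w\in W$, and one more place $v_1$, all totally split in $\tilde k$ and with large residue fields.

By weak approximation there is a non-trivial character of $\mathbb A/k$ that satisfies the hypotheses of 4.2 at $v_*$ and at the $v_w$, and whose component at $v_0$ is $\psi(c\,\cdot)$ with $c$ close to $1$. Apply Lemma 1.1.1 to $(f,\Phi)$ and to $(b(\zeta)f,\zeta\Phi)$. It allows us to assume that this component is $\psi$.

At $v_*$ and the $v_w$, let $f_v=\Phi_v$ be the functions of 4.2. By Lemma 4.1.2 there is an $a\in T(k)$ with $D(a)\ne0$ and with $I(a,f_v)\ne0$ at these places.

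Let $\Sigma$ be a finite set containing $v_0,v_1,v_*$, the $v_w$, the places where $\tilde k/k$ or the additive character ramifies, and the places where $a$ is not a unit. Complete the choice of test functions as follows.

- At $v_0$, take $(f,\Phi)$.
- At the remaining places of $\Sigma$, including $v_1$, take matching functions supported on the open cells, with $I(a,f_v)\ne0$. They exist because the open cells are the products $N(k_v)\times T(k_v)\times N(k_v)$ and $T(k_v)\times N(k'_v)$.
- Outside $\Sigma$, take the unit functions. They match by Corollary 2.3.1, and $I(a,f_v)=1$.

Put $\mathbf f=\otimes f_v$ and $\boldsymbol\Phi=\otimes\Phi_v$.

For a compactly supported global function, only finitely many $a'\in T(k)$ have a non-zero Kloosterman integral. Indeed, each dominant weight $\lambda$ extends to a regular function on $G_{\tilde k}$ that is invariant under $\tau(N)\times N$. So $\lambda(a')\in\tilde k$ stays in a compact set of adeles, and finitely many such $\lambda$ determine $a'$. After shrinking the support at $v_1$ in the $T$-coordinate, we therefore have
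$$\sum_{a'\in T(k)}D(a')\prod_{v\ne v_0}I(a',f_v)=D(a)\prod_{v\ne v_0}I(a,f_v)\ne0.\tag{3}$$

### 5.2. The geometric side

Let $Z$ be the maximal central torus of $G$, and write $[\,\cdot\,]$ for adelic points modulo rational points. Let $\omega$ be a character of $[Z]$ of finite order. For global test functions $\mathbf f_1,\boldsymbol\Phi_1$, define functions on $[G]$ and $[G_{k'}]$ by
$$P_{\mathbf f_1}(g)=\int_{[Z]}\int_{[N]}\sum_{\gamma\in G(k)}\mathbf f_1(z\,\tau(n)\gamma g)\,\theta(n)\,\omega(z)\,dn\,dz,$$
$$\Theta_{\boldsymbol\Phi_1}(g)=\int_{[Z]}\sum_{s\in S(k)}\boldsymbol\Phi_1(z\,(s\cdot g))\,\eta(\delta(z))\,\omega(z)\,dz .$$
The integrands have compact support in $z$, by the product formula applied to the rational characters of $G$. Both constructions commute with right translation and produce functions with a central character of finite order.

Let $\mathcal W$ and $\mathcal W'$ denote integration against $\theta$ over $[N]$ and against $\theta'$ over $[N_{k'}]$. Suppose that the components at $v_1$ are supported on the open cells. Then only the open cells contribute, and unfolding gives
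$$\mathcal W(P_{\mathbf f_1})-\mathcal W'(\Theta_{\boldsymbol\Phi_1})=\int_{[Z]}\omega(z)\sum_{a'\in T(k)}\Big(I(za',\mathbf f_1)-\eta(\delta(za'))J(za',\boldsymbol\Phi_1)\Big)dz.\tag{4}$$

Take $\mathbf f_1=b(\zeta)\mathbf f$ and $\boldsymbol\Phi_1=\zeta\boldsymbol\Phi$, with the operators acting at $v_0$. The sum in (4) is a locally constant, compactly supported function of $z$, and its value at $z=1$ is (3). Characters of finite order are dense in the dual of $[Z]$. So we can fix $\omega$ such that
$$\mathcal W(b(\zeta)P_{\mathbf f})\ne\mathcal W'(\zeta\,\Theta_{\boldsymbol\Phi}).\tag{5}$$

### 5.3. The spectral side

The functions $P_{\mathbf f}$ and $\Theta_{\boldsymbol\Phi}$ are cuspidal, because of the test function at $v_w$ for $w$ a Coxeter element. Over a function field, the smooth cuspidal functions with a given unitary central character form a semisimple representation. So $P_{\mathbf f}$ and $\Theta_{\boldsymbol\Phi}$ generate finite direct sums of irreducible cuspidal representations, which we denote by $\pi$ and $\Pi$ respectively.

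Let $\mathcal T$ be the tensor product of the Bernstein centre at $v_*'$ and of the spherical Hecke algebras at $v'$ and $v''$, for all $v\notin\Sigma$ split in $k'$. It acts on the relevant vectors for $G_{k'}$. It also acts on those for $G$, through the identifications $k'_{v'}=k'_{v''}=k_v$.

For $u\in\mathcal T$, the functions $u\mathbf f$ and $u\boldsymbol\Phi$ still agree at the split places. This is clear for operators at $v'$. An operator at $v''$ acts on $\Phi_v$ from the left, through $\tau$. But $\tau$ fixes each spherical double coset and the spherical algebra is commutative, so this is the same as acting from the right. Formula (4) therefore gives
$$\mathcal W(uP_{\mathbf f})=\mathcal W'(u\,\Theta_{\boldsymbol\Phi})\qquad(u\in\mathcal T).$$
Decompose $P_{\mathbf f}=\sum_\xi P_\xi$ and $\Theta_{\boldsymbol\Phi}=\sum_\xi\Theta_\xi$ according to the characters $\xi$ of $\mathcal T$. The sums are finite. By linear independence of characters,
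$$\mathcal W(P_\xi)=\mathcal W'(\Theta_\xi)\qquad\text{for every }\xi.\tag{6}$$

By (P2), each constituent gives a parameter of $\mathrm{Gal}_{k'}$: the parameter of $\Pi$, or the restriction of the parameter of $\pi$. Take any two constituents with the same $\xi$, on the same side or on opposite sides. Their parameters satisfy the three hypotheses of Theorem 3.

1. The places of $k'$ that are split over $k$ have density one, and outside $\Sigma$ the character $\xi$ determines the Satake parameters at these places.
2. The places $v_w$ split totally in $\tilde k$, so Lemma 4.2.1 shows that the group $H$ is large.
3. At $v_*'$, the character $\xi$ determines the cuspidal support, hence the parameter. This parameter is principal by Lemma 4.2.2.

All the parameters attached to $\xi$ are therefore conjugate. Let $\varphi_\xi$ be the semisimplification of their restriction to $W_E$. By (P2), every constituent belonging to $\xi$ satisfies $\varphi_{\Pi_{v_0}}=\varphi_\xi$ or $\varphi_{\pi_{v_0}}|_{W_E}=\varphi_\xi$. Consequently
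$$b(\zeta)P_\xi=\zeta(\varphi_\xi)P_\xi,\qquad\zeta\,\Theta_\xi=\zeta(\varphi_\xi)\Theta_\xi .$$
Multiply (6) by $\zeta(\varphi_\xi)$ and sum over $\xi$. The result contradicts (5), and Theorem 1 is proved. $\square$

## 6. Further remarks

### 6.1. Idempotents

**Corollary 6.1.1.** *Let $\Omega$ be one of the following sets of parameters of $W_E$:*

1. *the set of all parameters with a given restriction to inertia;*
2. *for $G$ semisimple, a single parameter that factors through no proper parabolic subgroup.*

*Let $e_E$ project onto the representations of $G(E)$ with parameter in $\Omega$. Let $e_F$ project onto the representations of $G(F)$ whose parameter restricts to an element of $\Omega$. If $f$ and $\Phi$ match, then so do $e_Ff$ and $e_E\Phi$.*

*Proof.* By (P1), these sets of representations are unions of Bernstein components. In the second case they consist of supercuspidal representations. So the characteristic function of $\Omega$ is admissible. $\square$

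In the second case, this is an identity between the relative Bessel functions of a supercuspidal packet of $G(E)$ and the Bessel functions of the representations in its base change fibre.

### 6.2. What is not proved

Theorem 1 concerns the orbits in the open cell. I have not treated the singular orbits, such as the one in Theorem 5 of [N2]. The theorem also does not separate two representations with the same semisimple parameter.

With the parameters of Fargues and Scholze, the statement makes sense over $p$-adic fields, and I expect it to hold there. The present proof does not reach that case, because (P2) is not available over number fields for general $G$.
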